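# On polynomial Jordan-type bounds for finite groups of diffeomorphisms of arbitrary manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Hurwitz's theorem bounds the order of a finite group acting on a closed surface of genus $g>1$ linearly in $g$, and Mecchia and Zimmermann obtained polynomial Jordan-type bounds for finite groups of isometries of hyperbolic handlebodies. We prove a polynomial bound for all smooth actions on all compact manifolds. A finite group of diffeomorphisms of a compact connected $d$-manifold has a nilpotent normal subgroup whose index is bounded by a polynomial, depending only on $d$, in the total Betti number and the order of the torsion of the homology. This is a polynomial form of the revised Ghys conjecture, whose qualitative form is a theorem of Csikós, Pyber and Szabó. For homologically trivial actions the index is bounded in terms of the dimension alone. If the Euler characteristic is non-zero, there is an abelian normal subgroup of polynomially bounded index. We also obtain a uniform polynomial lower bound for the growth of homology in finite regular coverings.*

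*2020 Mathematics Subject Classification:* 57S17, 57M10, 20D25, 20J06

*Key words and phrases:* finite group action, Jordan-type bound, Hurwitz bound, Fitting subgroup, homology growth.

## 1. Introduction

Throughout, actions of finite groups on manifolds are smooth and faithful. Manifolds are connected and have finitely generated integral homology. They need not be compact or orientable, and they may have boundary.

The model for our results is Hurwitz's bound $84(g-1)$ for orientation-preserving actions on a closed surface of genus $g>1$. Zimmermann proved the bound $12(g-1)$ for 3-dimensional handlebodies ([Z1]). He also proved a quadratic bound for actions on a connected sum of $g$ copies of $S^2\times S^1$ which are faithful on the fundamental group ([Z2]). A manifold with a circle action has finite symmetry groups of every order, so in general one looks for a Jordan-type bound, that is, a bound for the index of an abelian normal subgroup. Mecchia and Zimmermann [MZ] used Schottky groups to find such a bound, polynomial in $g$, for isometric actions on hyperbolic handlebodies of each dimension.

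For general manifolds the results known to us are qualitative (see the survey [Mu2]). Mundet i Riera [Mu1] proved that a Jordan-type bound exists for homology spheres and for manifolds of non-zero Euler characteristic. Csikós, Pyber and Szabó [CPS] showed that there is none for $T^2\times S^2$. They then proved, even for homeomorphisms, the revised conjecture of Ghys: there is always a *nilpotent* normal subgroup whose index is bounded in terms of the dimension and the homology.

Their proof passes to the subgroup acting trivially on homology. It uses Minkowski's bound for the finite subgroups of ${\rm GL}(b,\mathbb Z)$, which grows faster than exponentially in $b$. This step cannot be made polynomial, even in dimension three (Example 3). We show that a polynomial bound holds nevertheless.

Let $b(M)$ be the sum of the Betti numbers of $M$, let $t(M)$ be the order of the torsion subgroup of $H_*(M;\mathbb Z)$, and put
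$$h(M)=2\,b(M)\,t(M).$$

**Theorem 1.** *For every $d\ge1$ there is a constant $c=c(d)$ such that every finite group $G$ of diffeomorphisms of a $d$-manifold $M$ has a nilpotent normal subgroup of index at most $h(M)^c$. If $G$ acts trivially on $H_*(M;\mathbb Z)$, it has such a subgroup of index at most $2^c$.*

The examples in section 6 show that the torsion is needed and that no bound of less than linear growth holds. In two situations "nilpotent" can be improved.

**Corollary.** *Let $G$ be a finite group of diffeomorphisms of a $d$-manifold $M$. For a constant $c$ depending only on $d$:*

*i) If $G$ has no non-trivial abelian normal subgroup, for instance if $G$ is non-abelian simple, then $|G|\le h(M)^c$.*

*ii) If $M$ is compact and $\chi(M)\neq0$, then $G$ has an abelian normal subgroup of index at most $h(M)^c$.*

For homology spheres, i) is the finiteness theorem of Guazzi and Zimmermann [GZ]. Part ii) makes the bound of [Mu1] polynomial. It extends the Jordan-type bound of [MZ], with a larger degree, from isometries of handlebodies to all smooth actions on all compact manifolds of non-zero Euler characteristic.

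For free actions no manifold structure is needed.

**Theorem 2.** *The conclusions of Theorem 1 also hold when $M$ is a connected regular covering of a $d$-dimensional CW-complex, with finite covering group $G$ and with $H_*(M;\mathbb Z)$ finitely generated.*

This is a lower bound for the growth of homology. For example, every covering with a non-abelian simple covering group $G$ satisfies $h(M)\ge|G|^{1/c}$, and the exponent depends on nothing but the dimension of the base.

Our proof uses the classification of the finite simple groups, as does [CPS], and we make no attempt to optimize the degree $c$. Two problems remain.

**Questions.** i) Is there a bound $C(d)\,h(M)^c$ with a degree $c$ independent of $d$?

ii) Does Theorem 1 hold for finite groups of homeomorphisms?

The plan of reducing a Jordan-type theorem to subgroups of a special form comes from [MT] and [CPS]. The new difficulty is that cohomological methods treat one prime at a time, and a polynomial loss at each prime does not give a polynomial bound in total. Propositions 1 and 3 overcome this by showing that the contributions of the different primes multiply inside the rational cohomology. Large alternating composition factors need a separate argument, because their solvable subgroups are too small to control their order.

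Section 2 contains the homological algebra, and section 3 applies it to the sections of $G$. Section 4 treats solvable groups. The theorems and the Corollary are proved in section 5, and the examples follow in section 6.

## 2. Complexes of projective modules

In this section $G$ is any finite group, $p$ is a prime, $k$ is the algebraic closure of $\mathbb F_p$, and $n\ge2$. Ideals are two-sided. The *rank* of a $p$-group is the least $r$ such that every subgroup is generated by $r$ elements. We write $P(G)$ for the projective cover of the trivial $kG$-module.

An *$n$-complex over $G$* is a cochain complex $D$ of projective $kG$-modules, not necessarily finitely generated, concentrated in degrees $0,\dots,n$. Direct summands of $D$ and restrictions of $D$ to subgroups are again $n$-complexes. If $N$ is normal in $G$, the invariants $D^N$ form an $n$-complex over $G/N$.

For a subgroup $N$ and a finite-dimensional $kG$-module $L$, let $H^*(N;D\otimes L)$ denote the cohomology of $(D\otimes L)^N$. It vanishes in degrees above $n$. Since projective $kG$-modules are injective, there is a spectral sequence
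$$E_2^{i,j}=H^i(N;H^j(D)\otimes L)\ \Longrightarrow\ H^{i+j}(N;D\otimes L).\tag{1}$$
If $j$ is the lowest degree with $H^j(D)\ne0$, then $H^j(D^N)=H^j(D)^N$. This is non-zero whenever $N$ is a $p$-group.

The first lemma is related to the inequalities for Loewy lengths of Carlsson and Baumgartner ([AP, Theorem 1.4.14]) and of [ABIM]. We need a statement for an arbitrary ideal in place of the radical.

**Lemma 1.** *Let $D$ be an $n$-complex over $G$ whose lowest non-zero cohomology module has a non-zero $G$-invariant element. Let $J$ be an ideal of $kG$ with $J^mH^*(D)=0$.*

*i) If $G=G_0\times\dots\times G_n$ and $\nu_i$ is the sum of the elements of $G_i$, then $\nu_i\notin(J\cap kG_i)^{m(n+1)}$ for some $i$.*

*ii) If $G$ is a direct product of $m(n+1)^2$ groups $G_i$, then $\dim P(G_i)\le\dim kG/J$ for some $i$.*

*Proof.* i) Suppose that the assertion fails. Let $\Delta_i$ be the augmentation ideal of $kG_i$, regarded as a $G$-module. Put
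$$N_i=G_0\times\dots\times G_{i-1},\qquad L_i=\Delta_0\otimes\dots\otimes\Delta_{i-1},$$
with $N_0=1$ and $L_0=k$. Let $j$ be the lowest degree with $H^j(D)\neq0$. For $0\le i\le n+1$ we construct a class $\alpha_i\in H^{j+i}(G;D\otimes L_i)$ with non-zero restriction to $N_i$. This is a contradiction, since $\alpha_{n+1}$ has degree greater than $n$.

The class $\alpha_0$ exists by hypothesis. Let $\alpha_{i+1}$ be the image of $\alpha_i$ under the connecting homomorphism of
$$0\to L_{i+1}\to L_i\otimes kG_i\to L_i\to0.$$
Assume that $\alpha_{i+1}$ restricts to zero on $N_{i+1}$. Then the restriction of $\alpha_i$ to $N_{i+1}$ comes from $H^*(N_{i+1};D\otimes L_i\otimes kG_i)$.

Put $E=(D\otimes L_i)^{N_i}$. The map $x\mapsto\sum_{g\in G_i}gx\otimes g$ identifies $E$ with $(E\otimes kG_i)^{G_i}$, and turns the augmentation $(E\otimes kG_i)^{G_i}\to E$ into multiplication by $\nu_i$. So the restriction of $\alpha_i$ to $N_i$ lies in $\nu_iH^*(E)$.

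The group $G_i$ centralizes $N_i$ and acts trivially on $L_i$. It therefore acts on the spectral sequence (1) for $E$ through its action on $H^*(D)$. This spectral sequence has at most $n+1$ rows, each annihilated by $(J\cap kG_i)^m$. Hence $\nu_iH^*(E)=0$, contrary to the choice of $\alpha_i$. So $\alpha_{i+1}$ has the required property.

ii) Collect the factors into $n+1$ groups of $m(n+1)$ factors each. The sum of the elements of a direct product is the product of the corresponding sums, so by i) some original factor $G_i$ has $\nu_i\notin J$. The module $P(G_i)$ is isomorphic to a left ideal of $kG_i$ with socle $k\nu_i$. This left ideal meets $J$ trivially, and so it embeds in $kG/J$. ∎

For a finite abelian group $A$, let $e(A)$ be the least index of a subgroup generated by $n$ elements. If $A$ is a $p$-group with cyclic factors of orders $a_1\ge a_2\ge\dots$, then $e(A)=a_{n+1}a_{n+2}\cdots$. In general $e(A)$ is the product of its values on the Sylow subgroups, and
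$$|A|\le(\exp A)^n\,e(A).\tag{2}$$

**Lemma 2.** *Let $D$ be an $n$-complex over an abelian $p$-group $A$, with $H^*(D)\ne0$. Let $J$ be an ideal of codimension at most $\gamma$ with $J^mH^*(D)=0$. Then $e(A)\le(2\gamma)^{c}$, where $c$ depends only on $m$ and $n$.*

*Proof.* Extend the sequence $a_1,a_2,\dots$ by ones, and apply Lemma 1 i) to the first $n+1$ cyclic factors. The group algebra of the $i$-th factor is $k[x]/(x^{a_i})$. The sum of its elements is $x^{a_i-1}$, and $J$ meets it in an ideal $(x^\ell)$ with $\ell\le\gamma$. It follows that $a_{n+1}\le m(n+1)\gamma$.

Put $s=m(n+1)^2$, and distribute the cyclic factors into $s$ subgroups according to their indices modulo $s$. Each of these subgroups has order at least $a_sa_{2s}a_{3s}\cdots$. For a $p$-group the projective cover of $k$ is the group algebra, so Lemma 1 ii) gives $a_sa_{2s}\cdots\le\gamma$. Therefore
$$e(A)\le a_{n+1}^{\,s}\,(a_sa_{2s}\cdots)^s\le\big(m(n+1)\gamma^2\big)^s.\qquad ∎$$

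To pass to factor groups we use a theorem of Symonds [Sy, Theorem 1.3]. It implies that a $p$-group $S$ of rank $r\ge1$ satisfies
$$\dim H^i(S;k)\le\binom{r(\lceil\log_2r\rceil+4)+i-1}{i}.\tag{3}$$

**Lemma 3.** *Let $D$ be an $n$-complex over $G$, and let $J$ be an ideal of codimension at most $\gamma$ with $J^mH^*(D)=0$. Let $N$ be a normal subgroup whose Sylow $p$-subgroups have rank at most $r$. Then there is an ideal $J'$ of $k[G/N]$ such that $(J')^{m(n+1)^2}H^*(D^N)=0$ and $J'$ has codimension at most $\gamma^2(r+2)^c$, where $c$ depends only on $n$.*

*Proof.* Put $\Lambda=kG/J$ and $I={\rm Hom}_k(\Lambda,k)$. Let $J'$ be the annihilator of the $G/N$-module $W=\bigoplus_{i\le n}H^i(N;I)$. Restriction to a Sylow $p$-subgroup $S$ of $N$ is injective, and $\dim H^i(S;I)\le\gamma\dim H^i(S;k)$. Since $J'$ has codimension at most $(\dim W)^2$, the stated bound follows from (3).

Every $\Lambda$-module $V$ embeds in a direct sum of copies of $I$, with a $\Lambda$-module $V'$ as cokernel. The exact sequence
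$$H^{i-1}(N;V')\to H^i(N;V)\to\textstyle\bigoplus H^i(N;I)$$
shows by induction that $(J')^{i+1}$ annihilates $H^i(N;V)$ for $i\le n$. Each $H^j(D)$ has a filtration of length $m$ whose factors are $\Lambda$-modules. Hence $(J')^{m(n+1)}$ annihilates $H^i(N;H^j(D))$ for $i\le n$, and (1) gives the result. ∎

The next lemma follows eigenvalues through a spectral sequence, an idea used for the same purpose in [CPS]. By working with a single eigenvector in the group algebra we avoid any dependence on the dimension of $H^*(D)$.

**Lemma 4.** *Let $\langle g\rangle$ be a cyclic group of order prime to $p$. Suppose that $g$ acts irreducibly, as an automorphism of order $m$, on an elementary abelian group $V$ of order $p^f$. Let $D$ be an $n$-complex over $V\rtimes\langle g\rangle$ with $H^*(D)\ne0$. Then $g$ has two eigenvalues on $H^*(D)$, possibly equal, whose quotient has order at least $m/n^f$.*

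*Proof.* Let $\mathfrak m$ be the augmentation ideal of $kV$. Choose eigenvectors $x_1,\dots,x_f\in\mathfrak m$ of $g$ which give a basis of $\mathfrak m/\mathfrak m^2\cong V\otimes k$. Then $kV=k[x_1,\dots,x_f]/(x_1^p,\dots,x_f^p)$. So, with $x=x_1$, the modules $D^j$ are free over $R=k[x]/(x^p)$. We have $gxg^{-1}=\lambda x$, where $\lambda$ has order $m$, and $m$ divides $p^f-1$.

If $x$ acts non-trivially on $H^*(D)$, then two eigenvalues of $g$ have quotient $\lambda$ and we are done. Assume that $x$ acts as zero.

Consider the free resolution of $k$ over $R$ whose maps are alternately $x$ and $x^{p-1}$. It is $g$-equivariant if $g$ multiplies the $i$-th generator by $w_i$, where
$$w_{2a}=\lambda^{ap},\qquad w_{2a+1}=\lambda^{ap+1}.$$
Mapping this resolution to $D$ gives a spectral sequence with $E_2^{i,j}=H^j(D)$, on which $g$ acts by $w_i^{-1}$ times its usual action. It converges to the cohomology of ${\rm Hom}_R(k,D)$, which vanishes above degree $n$.

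Let $j$ be the lowest degree with $H^j(D)\ne0$, and take $2a>n$. All differentials leaving $E^{2a,j}$ vanish, so some differential
$$d_r:E_r^{2a-r,\,j+r-1}\to E_r^{2a,\,j},\qquad 2\le r\le n+1,$$
is non-zero. Hence two eigenvalues of $g$ on $H^*(D)$ have quotient $w_{2a}/w_{2a-r}$.

If $r=2u$, this quotient is $\lambda^{up}$, and $\gcd(m,up)\le u\le n$. If $r=2u-1$, then $2\le u\le n$ and the quotient is $\lambda^{up-1}$. A common divisor of $m$ and $up-1$ divides both $p^f-1$ and $u^fp^f-1$, and hence divides $u^f-1\ne0$. In both cases the order is at least $m/n^f$. ∎

## 3. Abelian sections and direct products

From now on $G$ and $M$ are as in Theorem 1 or Theorem 2, and $n=d+d^2$. Let $\beta$ be the dimension of the subalgebra of ${\rm End}\,H^*(M;\mathbb C)$ spanned by $G$. Let $\mathcal T$ be the torsion subgroup of $H^*(M;\mathbb Z)$, and let $\mathcal T_0$ be its subgroup generated by the elements $gx-x$ with $g\in G$, $x\in\mathcal T$. Write $\tau=|\mathcal T_0|$, let $\tau_p$ be the $p$-part of $\tau$, and put
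$$h=2\beta\tau.$$
Then $h\le h(M)^2$, and $h=2$ for a homologically trivial action.

We call a number *polynomially bounded* if it is at most $h^c$ for a constant $c$ depending only on $d$. Let $F(G)$ denote the Fitting subgroup, the largest nilpotent normal subgroup of $G$. Both theorems will follow once we show that $|G:F(G)|$ is polynomially bounded.

There is a connected free $G$-CW-complex $X$ of dimension at most $n$ with, for every $p$, an equivariant spectral sequence
$$E_2^{i,j}=H^i(M;k)\otimes W^j\ \Longrightarrow\ H^{i+j}(X;k),\tag{4}$$
where $W^0=k$ and $G$ acts trivially on $W^*$. For Theorem 2 take $X=M$. For Theorem 1 choose an invariant Riemannian metric, and let $X$ be the bundle of unitary frames of $TM\otimes\mathbb C$ over the interior of $M$. An isometry fixing a frame is the identity, so $G$ acts freely on $X$, and we lift a triangulation of $X/G$. Here $W^*=H^*({\rm U}(d);k)$.

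The cellular cochain complex $D=C^*(X;k)$ is an $n$-complex over $G$.

By the universal coefficient theorem, $H^*(M;k)$ has a $G$-invariant filtration with the following five factors:

- the module $(H^*(M;\mathbb Z)/\mathcal T)\otimes k$;
- two trivial modules;
- two modules $U_p\otimes k$ and $U'_p\otimes k$, where $U_p$ is the image of $\mathcal T_0$ in $\mathcal T/p\mathcal T$ and $U_p'$ is the subgroup of $\mathcal T_0$ annihilated by $p$.

Both $U_p$ and $U'_p$ have order at most $\tau_p$.

Let $\mathcal O$ be the localization of $\mathbb Z[e^{2\pi i/|G|}]$ at a prime above $p$, and embed its residue field in $k$. For a subgroup $B\le G$ of order prime to $p$, this identifies the irreducible representations of $B$ over $\mathbb C$ with those over $k$. For an irreducible character $\psi$ of $B$, let $\varepsilon_\psi\in\mathcal OB$ be its central idempotent, and put $D_\psi=\varepsilon_\psi D$.

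**Lemma 5.** *Suppose that $\psi$ occurs in $H^*(M;\mathbb C)$, and let $K\le G$ centralize $B$. Let $\beta_\psi$ be the dimension of the algebra spanned by $K$ on $\varepsilon_\psi H^*(M;\mathbb C)$. Then $D_\psi$ is an $n$-complex over $K$ with non-zero cohomology. Moreover $J^{5(n+1)}H^*(D_\psi)=0$ for an ideal $J$ of $kK$ of codimension at most $2\beta_\psi\tau_p^2$.*

*Proof.* The complex $D_\psi$ is a $K$-invariant direct summand of $D$. The lattice $L=\varepsilon_\psi((H^*(M;\mathbb Z)/\mathcal T)\otimes\mathcal O)$ is non-zero, so $\varepsilon_\psi H^i(M;k)\ne0$ for some $i$. For the least such $i$, the term $\varepsilon_\psi E_2^{i,0}$ of (4) survives. So $H^*(D_\psi)\ne0$.

The image of $\mathcal OK$ in ${\rm End}(L)$ is free of rank $\beta_\psi$. Hence an ideal of $kK$ of codimension $\beta_\psi$ annihilates $L\otimes k$. Let $J$ be its intersection with the augmentation ideal and with the annihilators of $U_p\otimes k$ and $U'_p\otimes k$. If $\tau_p=p^\rho$, the codimension of $J$ is at most
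$$\beta_\psi+1+2\rho^2\le2\beta_\psi\tau_p^2.$$
The ideal $J^5$ annihilates $\varepsilon_\psi H^*(M;k)$, and the last assertion follows from (4). ∎

A *section* of $G$ is a factor group of a subgroup. If $K$ is minimal among the subgroups mapping onto a given section, then the kernel lies in the Frattini subgroup of $K$. Hence a nilpotent section is the image of a nilpotent subgroup, and a solvable section is the image of a solvable subgroup.

**Proposition 1.** *For every abelian section $A$ of $G$, the number $e(A)$ is polynomially bounded.*

*Proof.* The section $A$ is an image of a nilpotent subgroup $S=\prod_pS_p$. Let $e_p$ be the largest value of $e$ on the abelian sections of the Sylow subgroup $S_p$, so that $e(A)\le\prod_pe_p$. The rank of $S_p$ is at most $n+\log_2e_p$.

Let $\Psi$ be the set of irreducible characters of $S$ occurring in $H^*(M;\mathbb C)$. Fix $p$, and let $B$ be the product of the other Sylow subgroups. For an irreducible character $\psi$ of $B$ occurring in $H^*(M;\mathbb C)$, the number in Lemma 5 for the group $S_p$ is
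$$\beta_\psi=\sum_{\chi\otimes\psi\in\Psi}\chi(1)^2.$$
Let $\beta_p$ be the least of these numbers. We claim that
$$\prod_p\beta_p\le\sum_{\theta\in\Psi}\theta(1)^2\le\beta.\tag{5}$$

The middle term is the dimension of the algebra spanned by $S$, which gives the second inequality. For the first, regard $\Psi$ as a non-empty subset of the product of the sets ${\rm Irr}(S_p)$, and give each character $\chi$ the weight $\chi(1)^2$. Every non-empty fibre of $\Psi$ in the direction of $p$ has weight at least $\beta_p$. Fix the coordinate at one prime $q$. By induction on the number of primes, each non-empty slice has weight at least $\prod_{p\ne q}\beta_p$. The values of the $q$-coordinate with non-empty slice have total weight at least $\beta_q$. This proves (5).

Now choose $\psi$ with $\beta_\psi=\beta_p$, and an abelian section $K/N$ of $S_p$ with $e(K/N)=e_p$. The complex $D_\psi^N$ has non-zero cohomology, because $N$ is a $p$-group. Lemmas 5, 3 and 2 give
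$$e_p\le\big(2\beta_p\tau_p\,(n+2+\log_2e_p)\big)^{c}.$$
The logarithmic factor contributes at most a constant times $\sqrt{e_p}$. Hence $e_p\le(2\beta_p\tau_p)^{c_1}$, with $c_1$ depending only on $d$.

If $\beta_p\tau_p\ge2$, then $e_p\le(\beta_p\tau_p)^{2c_1}$. By (5), these primes contribute at most $(\beta\tau)^{2c_1}$ in total. For the other primes $e_p\le2^{c_1}$. Since $e_p$ is a power of $p$, it is then $1$ unless $p\le2^{c_1}$. So these primes contribute a factor bounded in terms of $d$. ∎

We record two immediate consequences.

**(R1)** Every section of $G$ of prime power order has rank at most $c\log h$, with $c$ depending only on $d$.

**(R2)** If a section of $G$ is a direct product of elementary abelian groups, each of rank greater than $2n$, then its order is polynomially bounded. Indeed, such a section $A$ satisfies $|A|\le e(A)^2$.

**Proposition 2.** *Let $p=2$ and $s=5(n+1)^5$. If $\Gamma_1\times\dots\times\Gamma_s$ is a section of $G$, then $\dim P(\Gamma_j)$ is polynomially bounded for some $j$.*

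*Proof.* Write the section as $K/N$. Apply Lemma 5 with $B=1$, and then Lemma 3 together with (R1). We obtain an ideal $J'$ of $k[K/N]$, of polynomially bounded codimension, whose $5(n+1)^3$-th power annihilates $H^*(D^N)$. Since $H^0(D^N)=k$, Lemma 1 ii) applies. ∎

## 4. Solvable groups

We begin with a single coprime automorphism, and use the standard facts on coprime actions from [Go, chapter 5]. An automorphism of order prime to $p$ of a $p$-group $S$ is trivial in each of the following cases:

- it is trivial on the Frattini factor group $S/\Phi(S)$;
- it is trivial on an invariant normal subgroup and on the factor group;
- $S$ is abelian and the automorphism fixes the elements of order $p$;
- it is trivial on Thompson's critical subgroup, a characteristic subgroup $C$ for which $C/Z(C)$ is elementary abelian ([Go, Theorem 5.3.11]).

**Proposition 3.** *Let $N=\prod_pN_p$ be a nilpotent subgroup of $G$ whose Sylow subgroups have rank at most $2n$. Let $g\in G$ normalize $N$ and have order prime to $|N|$. Then the order of the automorphism of $N$ induced by $g$ is polynomially bounded.*

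*Proof.* Replacing each $N_p$ by a critical subgroup, we may assume that $N_p/Z(N_p)$ is elementary abelian. An automorphism of a finite vector space has order at most the number of its vectors. So, after replacing $g$ by a power $g^u$ with $u\le\tau^2$, we may assume that $g$ acts trivially on all the modules $U_p$ and $U'_p$.

Let $A$ be a subgroup of $\langle g\rangle$. For every prime $p$ dividing $|N|$, the characters of $A$ occurring in $H^*(M;k)$ are now exactly those occurring in $H^*(M;\mathbb C)$. We say simply that they *occur*. Let $\omega(A)$ be the largest order of a character of $A$ which occurs. This number does not increase on passing to a subgroup.

Since $g$ acts on cohomology by a rational matrix, $\omega=\omega(\langle g\rangle)$ satisfies $\varphi(\omega)\le\beta$, where $\varphi$ is Euler's function. Hence
$$\omega(\langle g\rangle)\le2\beta^2.\tag{6}$$

We consider non-trivial minimal $A$-invariant subgroups $V$ of two types.

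1. $V\le Z(N_p)$. In this case put $Z=1$.
2. $V\le N_p/Z(N_p)$, provided that $A$ centralizes $Z(N_p)$. In this case put $Z=Z(N_p)$.

Let $A'$ be the centralizer of $V$ in $A$, and let $m=|A:A'|$. We claim that
$$\omega(A)\ge\omega(A')\,m^{1/4}\qquad\text{if }m\ge n^{4n}.\tag{7}$$

Let $K$ be the preimage of $V$ in $N_p$. The group $A'$ centralizes $Z$ and $K/Z$, and so it is central in $KA$. Choose a character $\psi$ of $A'$ which occurs and has order $\omega(A')$. By Lemma 5, $D_\psi^Z$ is an $n$-complex over $KA/Z=V\rtimes A$ with non-zero cohomology.

Every character of $A$ in this cohomology extends $\psi$. It also occurs, by (1) and (4), because $A$ centralizes $Z$. The rank of $V$ is at most $2n$. So Lemma 4 gives two extensions $\psi_1,\psi_2$ of $\psi$ which occur, and whose quotient has order
$$m'\ge m/n^{2n}\ge\sqrt m.$$
Note that $m'$ divides $m$. We have
$${\rm ord}(\psi_1)\,{\rm ord}(\psi_2)\ge{\rm ord}(\psi)^2\,m',$$
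as one checks at each prime $q$. If $q$ does not divide ${\rm ord}(\psi)$, use that $m'$ divides the left side. If $q$ divides ${\rm ord}(\psi)$, then the $q$-part of each ${\rm ord}(\psi_i)$ is that of ${\rm ord}(\psi)\,m$, since $A$ is cyclic. One of $\psi_1,\psi_2$ therefore has order at least $\omega(A')m^{1/4}$, which proves (7).

Put $\ell=(n^{4n})!$ and start with $A=\langle g\rangle$. As long as there is, for some $p$, a subgroup $V$ of type 1 with $m\ge n^{4n}$, replace $A$ by $A'$. When there is none, replace $A$ by its subgroup of $\ell$-th powers. By Maschke's theorem this subgroup fixes all elements of order $p$ in each $Z(N_p)$, and so it centralizes $Z(N)$.

Now repeat the procedure with the subgroups of type 2, and pass to $\ell$-th powers once more. The final group centralizes $Z(N)$ and $N/Z(N)$, and hence $N$.

By (6) and (7), the product of all the indices $m$ used is at most $(2\beta^2)^4$. So the original element $g$ induces an automorphism of order at most $\tau^2\ell^2(2\beta^2)^4$. ∎

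We need two theorems on solvable groups ([MW, Theorems 3.5 and 1.12]). By the theorem of Pálfy and Wolf, a solvable group acting faithfully and completely reducibly on a finite module $V$, possibly of mixed characteristic, has order at most $|V|^{9/4}$. By the theorem of Gaschütz, if $H$ is solvable then $H/F(H)$ acts in this way on $F(H)/\Phi(H)$. In particular $|H|\le|F(H)|^4$.

**Proposition 4.** *For every solvable section $S$ of $G$, the index $|S:F(S)|$ is polynomially bounded.*

*Proof.* We may assume that $S$ is a subgroup of $G$. Write $F=F(S)=\prod_pF_p$ and $Q=F(S/F)$. Since $|S/F|\le|Q|^4$, it suffices to bound $|Q|$.

The group $S/F$ acts on each $V_p=F_p/\Phi(F_p)$. The Sylow $q$-subgroup of $Q$ acts faithfully on $\bigoplus_{p\ne q}V_p$. Indeed, the preimage of the kernel is normal in $S$, and its Sylow $q$-subgroups centralize $F_p$ for all $p\ne q$. So this preimage is nilpotent and equals $F$.

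Call $p$ *large* if $F_p$ has rank greater than $2n$, and *small* otherwise. By (R2), the product of the $|V_p|$ over the large primes is polynomially bounded. Let $Q^*$ consist of those $x\in Q$ whose $p'$-part acts trivially on $V_p$ for every large $p$. This is a subgroup, since $Q$ is nilpotent. By Maschke's theorem and the theorem of Pálfy and Wolf,
$$|Q:Q^*|\le\prod_{p\ {\rm large}}|V_p|^{9/4},$$
which is polynomially bounded.

The Sylow $q$-subgroup of $Q^*$ acts faithfully on the sum of the $V_p$ with $p$ small and $p\ne q$. Its image in each of these ${\rm GL}(V_p)$ is monomial over the algebraic closure, and so is an extension of an abelian group by a permutation group of degree at most $2n$. Hence the derived length of $Q^*$ is bounded in terms of $n$. By (2) and Proposition 1, applied to the factors of the derived series, it remains to bound the exponent $m$ of $Q^*$.

Choose $x\in Q^*$ of order $m$. For each prime $q$ dividing $m$, choose a small prime $p(q)\ne q$ such that the Sylow $q$-subgroup of $\langle x\rangle$ acts faithfully on $V_{p(q)}$. Colour the primes red or blue, independently and with equal probability. Let $\pi$ be the set of red primes $q$ dividing $m$ for which $p(q)$ is blue. Each $q$ lies in $\pi$ with probability $1/4$. So for some colouring the $\pi$-part $m_\pi$ of $m$ is at least $m^{1/4}$.

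Lift the $\pi$-part of $x$ to a $\pi$-element $g\in S$, and let $N$ be the product of the $F_p$ over the small blue primes. Then $g$ has order prime to $|N|$ and induces on $N$ an automorphism of order at least $m_\pi$. By Proposition 3, $m_\pi$ is polynomially bounded, and hence so is $m$. ∎

## 5. Permutation groups and the proof of Theorem 1

In this section projective covers are taken in characteristic 2. The following lemma will allow us to apply Proposition 2 to all alternating composition factors at once.

**Lemma 6.** *For every $s$ there are constants $C$ and $\delta>0$ with the following property. Every permutation group $\Gamma$ on a finite set $\Omega$ has subgroups $\Gamma_1,\dots,\Gamma_s$, with pairwise disjoint supports, such that for all $j$*
$$\dim P(\Gamma_j)\ge\big(|\Gamma|/C^{|\Omega|}\big)^{\delta}.$$

We first collect some facts needed in its proof.

If $N$ is normal in $H$, then
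$$\dim P(H)\ge\dim P(N)\cdot\dim P(H/N).\tag{8}$$
Indeed, the multiplicity of $P(N)$ in the restriction of $P(H)$ to $N$ is the dimension of the $N$-coinvariants of $P(H)$. These form a projective $H/N$-module with a trivial factor module.

For all sufficiently large $m$, the alternating group $A_m$ satisfies
$$\dim P(A_m)\ge|A_m|^{1/20}.\tag{9}$$
To see this, take the largest $a=2^i-1$ with $a^2\le m-2$. Then $a^2\ge m/5$, and $A_m$ contains the symmetric group of degree $a^2$. By James's criterion [J, Theorem 24.4], the Specht module of a partition $\mu$ has a trivial submodule in characteristic 2 if each $\mu_r$ is congruent to $-1$ modulo the least power of 2 exceeding $\mu_{r+1}$. This applies to the square partition $(a,\dots,a)$ of $a^2$. By Brauer reciprocity and the hook formula,
$$\dim P(A_m)\ge\frac{(a^2)!}{(2a)^{a^2}}\ge(a/6)^{a^2},$$
and (9) follows.

The remaining facts are due to Wielandt [W]. Call a subgroup $T$ of a finite group an *atom* if it is subnormal, perfect, and has exactly one maximal normal subgroup. Its simple factor group $\bar T$ is its *head*.

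**(W1)** Fix a composition series, and assign to an atom $T$ the factor $H/N$ with $T\le H$ and $T\not\le N$. This is a bijection from the atoms to the non-abelian factors, and $\bar T\cong H/N$.

**(W2)** If $T$ is an atom and $U$ is a subnormal subgroup not containing $T$, then $U$ normalizes $T$.

We recall the reason. If $H/N$ is perfect, the intersection of two subnormal supplements of $N$ in $H$ is again a supplement. For normal supplements one takes their commutator subgroup, and in general one uses induction along the two subnormal series. So there is a unique minimal subnormal supplement, and it is an atom when $H/N$ is non-abelian simple. Conversely, an atom $T\le H$ with $T\not\le N$ is the minimal subnormal supplement of $N$ in $TN$, and hence is normalized by $N$. This gives (W1). It also gives (W2), when applied to a subnormal series starting at $U$.

*Proof of Lemma 6.* Fix an integer $m_0$ which is sufficiently large in terms of $s$. In each orbit of $\Gamma$ choose a maximal chain of block systems, from the points to the whole orbit. A block $v$ with more than one point is a union of $m_v\ge2$ blocks of the next finer system, its *children*. Its stabilizer $\Gamma_v$ induces a primitive group $\Gamma(v)$ on them. We have $\sum_vm_v\le2|\Omega|$.

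Call $v$ *giant* if $m_v\ge m_0$ and $\Gamma(v)$ contains $A_{m_v}$. By [PS], a primitive group of degree $m$ not containing $A_m$ has order at most $4^m$. So $|\Gamma(v)|\le C_0^{m_v}$ for all other $v$, where $C_0\ge4$ depends only on $m_0$.

*Step 1: discarding composition factors.* List the blocks with more than one point as $v_1,v_2,\dots$, each before its children. Let $K_i$ be the subgroup stabilizing all children of $v_1,\dots,v_i$, with $K_0=\Gamma$. The $K_i$ form a subnormal series, and $K_{i-1}/K_i$ is a subnormal subgroup of $\Gamma(v_i)$. Hence the product of the orders of the abelian composition factors of $\Gamma$ is at most $C_0^{2|\Omega|}$.

For an atom $T$ of $\Gamma$, let $\mathcal V(T)$ be the set of $T$-invariant blocks on whose children $T$ acts non-trivially. Apply (W1) to $\Gamma_v$. The atoms $T$ with $v\in\mathcal V(T)$ correspond to distinct composition factors of $\Gamma(v)$. So a giant block lies in $\mathcal V(T)$ for at most one $T$. Also, the atoms for which $\mathcal V(T)$ contains a block that is not giant satisfy $\prod|\bar T|\le C_0^{2|\Omega|}$.

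For each remaining atom $T$ we have $\bar T\cong A_m$ with $m\ge m_0$, and $T$ induces $A_m$ in its natural action on the children of every $v\in\mathcal V(T)$. The support of $T$ is the disjoint union of these blocks $v$. Call $T$ *good* if
$$|{\rm supp}\,T|\le m^{5/4}.$$
If $T$ is not good, then
$$\log|\bar T|\le m\log m\le10\,|{\rm supp}\,T|^{9/10}\le10\sum_{v\in\mathcal V(T)}|v|^{9/10}.$$
The sizes of the blocks containing a given point at least double at each step, so
$$\sum_v|v|^{9/10}=\sum_{x\in\Omega}\ \sum_{v\ni x}|v|^{-1/10}\le|\Omega|\sum_{i\ge0}2^{-i/10}.$$
Combining these estimates with (W1), we find a constant $C$ with
$$\prod_{T\ {\rm good}}|\bar T|\ \ge\ |\Gamma|/C^{|\Omega|}.\tag{10}$$

*Step 2: good atoms are nested.* Let $T\ne T'$ be good atoms, with heads $A_m$ and $A_{m'}$, whose supports meet. Then some $v\in\mathcal V(T)$ meets some $v'\in\mathcal V(T')$, and $v\ne v'$. Interchanging $T$ and $T'$ if necessary, we may assume that $v'$ lies in a child of $v$. Then
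$$m'\le|v|/m\le m^{1/4},\qquad|{\rm supp}\,T'|\le m^{5/16}.$$
The $T$-orbit of a point of $v'$ has at least $m$ points, so $T$ does not normalize $T'$. By (W2), $T'<T$.

It follows that the maximal good atoms have pairwise disjoint supports. So do distinct conjugates of a good atom.

*Step 3: splitting a maximal good atom.* Let $T$ be a maximal good atom, with head $A_m$. Label the children of each $v\in\mathcal V(T)$ equivariantly by $1,\dots,m$, and let $\Omega_i$ be the union of the children with label $i$. Then $T$ permutes $\Omega_1,\dots,\Omega_m$ as $A_m$, and $|\Omega_i|\le m^{1/4}$.

Every good atom $T'<T$ is supported in a single $\Omega_i$. Otherwise its support would meet exactly $y$ of these sets, with $2\le y\le m^{5/16}$. It would then have at least $\binom my>m^{5/4}$ conjugates in $T$. This is impossible, since they have disjoint supports inside ${\rm supp}\,T$. By transitivity, the sum of the numbers $\log|\bar T'|$ over the good atoms supported in $\Omega_i$ is independent of $i$.

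Partition $\{1,\dots,m\}$ into sets $I_1,\dots,I_s$, each of size at least $\lfloor m/s\rfloor$. Let $T_j$ be the subgroup of elements of $T$ supported in $\bigcup_{i\in I_j}\Omega_i$. As $m\ge m_0$, Bertrand's postulate gives an odd prime $q$ with $|\Omega_i|<q\le|I_j|$.

A $q$-cycle on $I_j$ lifts to an element of $T$ of $q$-power order. This element acts trivially on every $\Omega_i$ which it stabilizes, and so it lies in $T_j$. The $q$-cycles generate the alternating group of $I_j$, so $T_j$ maps onto that group. The kernel contains the good atoms $T'<T$ supported in the sets $\Omega_i$ with $i\in I_j$, and they are atoms of the kernel.

For $m\ge m_0$ we have $|I_j|\ge m/2s$ and $|A_{|I_j|}|\ge|A_m|^{1/2s}$. By (W1), $T_j$ therefore has alternating composition factors of degree at least $m_0/2s$ whose orders have product at least
$$\Big(\prod_{T'\le T\ {\rm good}}|\bar T'|\Big)^{1/2s}.$$

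Finally, let $\Gamma_j$ be the direct product of the $T_j$ over all maximal good atoms $T$. These subgroups have pairwise disjoint supports. The inequalities (8), (9) and (10) give the assertion, with $\delta=1/40s$. ∎

*Proof of Theorems 1 and 2.* Let $R$ be the largest solvable normal subgroup of $G$. Then $F(R)=F(G)$, and $|R:F(G)|$ is polynomially bounded by Proposition 4. It remains to bound $|G/R|$. The socle of $G/R$ is a product $S_1\times\dots\times S_a$ of non-abelian simple groups, on which $G/R$ acts faithfully by conjugation.

Define a set $\Omega$ of subgroups of the socle as follows. A factor $S_i\cong A_m$ with $m\ge7$ contributes its $m$ subgroups of index $m$. Every other factor contributes the single subgroup $S_i$. Each $S_i$ has even order, and $A_m$ contains an elementary abelian 2-group of rank at least $m/4$. So (R1) gives
$$a\le|\Omega|\le c\log h.\tag{11}$$

Let $\Gamma$ be the permutation group induced by $G$ on $\Omega$. Apply Lemma 6 with the number $s$ of Proposition 2. Then $\Gamma_1\times\dots\times\Gamma_s$ is a section of $G$, so some $\dim P(\Gamma_j)$ is polynomially bounded. By (11), $C^{|\Omega|}$ is polynomially bounded as well. Hence so is $|\Gamma|$.

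The kernel of $G/R\to\Gamma$ normalizes every $S_i$ and centralizes the factors $A_m$ with $m\ge7$. So it embeds in the product of the groups ${\rm Aut}(S_i)$ over the other factors. Finite simple groups are generated by two elements, so $|{\rm Aut}(S_i)|\le|S_i|^2$. It therefore suffices to bound the product of the orders of these other factors. By (11) we may ignore all factors whose order is bounded in terms of $d$. By the classification, those which remain are of Lie type.

A simple group $S_i$ of Lie type in characteristic $p_i$ has an elementary abelian $p_i$-subgroup $E_i$ with $|E_i|\ge|S_i|^{\epsilon}$, for an absolute constant $\epsilon>0$ (see [GLS, section 3.3]). For bounded Lie rank one can take the centre of a root subgroup. For the classical groups of large rank one takes the centre of the unipotent radical of the stabilizer of a subspace of about half the dimension, totally singular if there is a form.

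By (R2), the factors for which $E_i$ has rank greater than $2n$ have polynomially bounded product. Every other factor satisfies $|S_i|\le p_i^{2n/\epsilon}$, so we may assume that $p_i\ge5$. Then $S_i$ has a section ${\rm PSL}(2,p_i)$, and hence a section which is a Frobenius group of order $p_i(p_i-1)/2$. The product of these Frobenius groups is a solvable section of $G$, and its Fitting subgroup has index
$$\prod_i\frac{p_i-1}2\ \ge\ \prod_ip_i^{1/3}.$$
By Proposition 4, $\prod_ip_i$ is polynomially bounded, and hence so is $\prod_i|S_i|$.

We have shown that $|G:F(G)|\le h^c$. Since $h\le h(M)^2$ in general and $h=2$ for homologically trivial actions, both theorems follow. ∎

*Proof of the Corollary.* In i) the Fitting subgroup is trivial, and Theorem 1 bounds $|G|$.

For ii), let $F_p$ be a Sylow subgroup of $F(G)$. Count the simplices of an equivariant triangulation of $M$ by orbits. This shows that some orbit of $F_p$ has size at most the $p$-part of $|\chi(M)|$. The stabilizer of a point of this orbit embeds in ${\rm O}(d)$. By Jordan's theorem it has an abelian subgroup of index bounded in terms of $d$. This index is a power of $p$, and so it equals 1 when $p$ is large in terms of $d$.

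Taking the product over all $p$, we obtain an abelian subgroup of $F(G)$ of index at most $C(d)\,|\chi(M)|\le C(d)\,b(M)$. By Theorem 1 its index in $G$ is bounded by a power of $h(M)$. Finally, by the theorem of Chermak and Delgado [I, Theorem 1.41], a finite group with an abelian subgroup of index $j$ has a characteristic abelian subgroup of index at most $j^2$. ∎

## 6. Examples

The Heisenberg groups acting on $T^2\times S^2$ in [CPS] show that "nilpotent" cannot be replaced by "abelian" in Theorem 1. The following examples concern the form of the bound.

**Example 1.** *The bound must grow at least linearly with $b(M)$.* A non-abelian finite simple group $G$ is generated by two elements. So it is the covering group of a regular covering $\Sigma$ of the closed surface of genus two. The surface $\Sigma$ has torsion-free homology and $b(\Sigma)=2|G|+4$, while $F(G)=1$. The products $\Sigma\times S^{d-2}$ give examples in all dimensions $d\ge3$.

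**Example 2.** *The torsion cannot be omitted.* By a theorem of Cooper and Long [CL], every finite group acts freely on some rational homology 3-sphere $M$, and here $b(M)=2$. For a non-abelian simple group $G$, the Corollary shows that every such $M$ satisfies $|H_1(M;\mathbb Z)|\ge\frac14|G|^{1/c}$, with an absolute constant $c$.

**Example 3.** *The subgroup acting trivially on homology need not have polynomially bounded index.* Let $p_1,\dots,p_r$ be the first $r$ odd primes, and put $m=p_1\cdots p_r$ and $2g=\sum_i(p_i-1)$. The curve $y^2=x^{p}-1$ has genus $(p-1)/2$, and it has an automorphism inducing a symplectic matrix of order $p$ on its first homology. The block sum of these matrices for $p_1,\dots,p_r$ is an element $\sigma\in{\rm Sp}(2g,\mathbb Z)$ of order $m$. Realize $\sigma$ by a diffeomorphism $f$ of the closed surface of genus $g$.

Let $M$ be the mapping torus of $f^m$. It is an $m$-fold cyclic covering of the mapping torus of $f$. Since $\sigma^m=1$, the closed 3-manifold $M$ has torsion-free homology and $b(M)=4g+4$. The covering group acts on the first homology of the fibre through $\sigma$, and so it acts faithfully on $H_1(M;\mathbb Z)$. Its order is $m\ge2^r$, whereas $h(M)=O(r^3)$.

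So the polynomial bound of [MZ] for the *order* of a group acting faithfully on the fundamental group has no analogue for general manifolds, although the Jordan-type bound has one.

## References

[ABIM] L.L. Avramov, R.-O. Buchweitz, S.B. Iyengar, C. Miller, *Homology of perfect complexes,* Adv. Math. 223 (2010), 1731–1781

[AP] C. Allday, V. Puppe, *Cohomological Methods in Transformation Groups,* Cambridge University Press 1993

[CL] D. Cooper, D.D. Long, *Free actions of finite groups on rational homology 3-spheres,* Topology Appl. 101 (2000), 143–148

[CPS] B. Csikós, L. Pyber, E. Szabó, *Finite subgroups of the homeomorphism group of a compact topological manifold are almost nilpotent,* arXiv:2204.13375

[GLS] D. Gorenstein, R. Lyons, R. Solomon, *The Classification of the Finite Simple Groups, Number 3,* Amer. Math. Soc. 1998

[Go] D. Gorenstein, *Finite Groups,* Harper and Row 1968

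[GZ] A. Guazzi, B. Zimmermann, *On finite simple groups acting on homology spheres,* Monatsh. Math. 169 (2013), 371–381

[I] I.M. Isaacs, *Finite Group Theory,* Graduate Studies in Mathematics 92, Amer. Math. Soc. 2008

[J] G.D. James, *The Representation Theory of the Symmetric Groups,* Lecture Notes in Math. 682, Springer 1978

[MT] I. Mundet i Riera, A. Turull, *Boosting an analogue of Jordan's theorem for finite groups,* Adv. Math. 272 (2015), 820–836

[Mu1] I. Mundet i Riera, *Finite group actions on homology spheres and manifolds with nonzero Euler characteristic,* J. Topol. 12 (2019), 744–758

[Mu2] I. Mundet i Riera, *Actions of large finite groups on manifolds,* arXiv:2303.07784

[MW] O. Manz, T.R. Wolf, *Representations of Solvable Groups,* London Math. Soc. Lecture Notes 185, Cambridge University Press 1993

[MZ] M. Mecchia, B. Zimmermann, *On finite groups of isometries of handlebodies in arbitrary dimensions and finite extensions of Schottky groups,* arXiv:1405.1979

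[PS] C.E. Praeger, J. Saxl, *On the orders of primitive permutation groups,* Bull. London Math. Soc. 12 (1980), 303–307

[Sy] P. Symonds, *Rank, coclass and cohomology,* arXiv:1902.02888 (the bound for $\dim H^i$ is stated in the introduction)

[W] H. Wielandt, *Eine Verallgemeinerung der invarianten Untergruppen,* Math. Z. 45 (1939), 209–244

[Z1] B. Zimmermann, *Über Abbildungsklassen von Henkelkörpern,* Arch. Math. 33 (1979), 379–382

[Z2] B. Zimmermann, *On finite groups acting on a connected sum of 3-manifolds $S^2\times S^1$,* Fund. Math. 226 (2014), 131–142
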